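\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[english]{babel}
\usepackage{enumerate}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{propri}[prop]{Properties}
\newtheorem{claim}[prop]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem*{nota}{Notations}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PA}{\mathsf{PA}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathsf{Id}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\hX}{\widehat X}

\title[Brin--Thompson groups and higher rank lattices]{Brin--Thompson groups and piecewise affine groups\\ Actions of higher rank lattices in all dimensions}
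\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Thompson's group $V$ does not contain $\SL_3(\Z)$, because it has no infinite subgroup with property (T). This argument fails for the higher dimensional Brin--Thompson groups $dV$, which have property (T) themselves when $d$ is large.

We show that every homomorphism from a lattice in a simple Lie group of real rank at least two to a group $dV$ has finite image, whatever the value of $d$. The same holds for irreducible lattices in semisimple groups having one such factor, and for all piecewise affine actions on polyhedra whose linear parts generate a virtually nilpotent group. Neither continuity nor an invariant measure is assumed.

In particular, no Brin--Thompson group contains a finite index subgroup of $\SL_k(\Z)$ for $k\geq3$.
\end{abstract}

\maketitle

\section{Introduction.}

\begin{defi}
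A \textbf{polytope} is the convex hull of a finite subset of $\R^d$, required to have non empty interior. A \textbf{polyhedron} is a finite union of polytopes.

\smallskip

A \textbf{piecewise affine transformation} of a polyhedron $X$ is given by two decompositions $X=\bigcup X_i=\bigcup X_i'$ into finitely many polytopes with disjoint interiors, and by affine maps $h_i$ with $h_i(X_i)=X_i'$. The $X_i$ are its \textbf{pieces} and their boundaries form its \textbf{break set}. Transformations that agree outside finitely many hyperplanes are identified. The resulting group is written $\PA(X)$.

\smallskip

The \textbf{Brin--Thompson group} $dV$ (\cite{Bri}) consists of the elements of $\PA([0,1]^d)$ for which the $X_i$ and $X_i'$ can be taken to be products of intervals $[\frac{j}{2^k},\frac{j+1}{2^k}]$ and the $h_i$ have positive diagonal linear parts.
\end{defi}

Thompson's group $V=1V$ acts properly on a Hilbert space by \cite{Far}, so it contains no infinite group with property (T). For $d\geq 2$ there are many more subgroups. For instance, every group that virtually embeds in a finitely generated right-angled Artin group embeds in some $dV$ (\cite{BBM}). As the $dV$ are finitely presented and simple, the problem of determining their subgroups is related to the Boone--Higman conjecture (see \cite{BBMZ}, and \cite{KS} for recent work on these subgroups). As far as we know, it was open whether $\SL_3(\Z)$, or any other lattice in a higher rank simple Lie group, embeds in some $dV$.

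\begin{rema}
The usual obstructions do not decide this question. The group $2V$ has distorted elements of infinite order (\cite{CS}). Fournier-Facio, Sauer and Schesler have proved that $dV$ has property (T) for large $d$ (\cite{FSS}). The word problem of $2V$ is coNP-complete (\cite{Bir}), while that of $\SL_3(\Z)$ is solvable in polynomial time.
\end{rema}

Moreover, lattices do act by piecewise affine maps once the dimension is large enough.
\begin{enumerate}
\item Cutting the torus open turns the linear action of $\SL_d(\Z)$ into an embedding of $\SL_d(\Z)$ in $\PA([0,1]^d)$.
\item The group $\SL_d(\R)$ acts faithfully on $(\R^d\setminus\{0\})/(x\sim 2x)$, so it embeds in $\PA(X)$ for $X=[-2,2]^d\setminus(-1,1)^d$.
\end{enumerate}

\begin{nota}
Throughout, $G$ is a connected semisimple Lie group with finite center and no compact factor, $G_1$ is a simple factor of $G$ \textbf{of real rank at least two}, and $\Gamma$ is an irreducible lattice in $G$. The main case is $G=G_1$. Other factors may have rank one, so $\Gamma$ need not have property (T).
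\end{nota}

Our main result is

\begin{theo}\label{theo1}
For every $d\geq1$, every homomorphism from $\Gamma$ to $dV$ has finite image.
\end{theo}

The proof does not use the shape of the pieces, only the linear parts of the maps. For a homomorphism $\rho:\Gamma\to\PA(X)$, let $L(\rho)<\GL_d(\R)$ be the group generated by all linear parts of elements of $\rho(\Gamma)$. We say that $\rho$ is \textbf{of nilpotent type} if $L(\rho)$ is torsion free and lies in a Zariski connected nilpotent algebraic group. In Section \ref{blow}, we blow up the break sets to get an action of $\Gamma$ by homeomorphisms of a compact space $\hX$. Most of the work goes into

\begin{prop}\label{inv}
Let $\rho$ be of nilpotent type and $\Sigma\subset\hX$ be non empty, closed and $\Gamma$-invariant. Then the suspension $\Gamma\backslash(G\times\Sigma)$ carries a $G_1$-invariant probability measure that projects to the Haar measure of $\Gamma\backslash G$.
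\end{prop}

From these measures we obtain finite orbits, and then

\begin{theo}\label{theo2}
Let $X$ be a polyhedron of any dimension and $\rho:\Gamma\to\PA(X)$ be a homomorphism. If $L(\rho)$ is virtually nilpotent, then $\rho(\Gamma)$ is finite.
\end{theo}

Here are some consequences.

\begin{coro}\label{coro1} \
\begin{enumerate}
\item No Brin--Thompson group contains a finite index subgroup of $\SL_k(\Z)$, $k\geq3$, or of $\mathrm{Sp}_{2k}(\Z)$, $k\geq2$.
\item Some group generated by finitely many finite state automorphisms of a rooted tree embeds in no Brin--Thompson group.
\end{enumerate}
\end{coro}

\begin{coro}\label{coro2}
An action of $\Gamma$ has finite image if it is by piecewise affine transformations with monomial linear parts, in any dimension, or by piecewise similarities of a polygon.
\end{coro}

Earlier finiteness results restrict the dimension or use an invariant volume. For interval exchanges and rectangle exchanges, infinite Kazhdan subgroups are excluded in \cite{DFG} and \cite{CL}. Piecewise affine groups in dimension one are treated in \cite{Cor}, and PL actions of certain lattices on surfaces in \cite{Ye}. The work on Zimmer's conjecture for diffeomorphisms (\cite{BRW}, \cite{BFH}) compares the number of Lyapunov exponents with the number of roots, and so requires $d$ to be small in terms of $G$.

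\smallskip

One step of our proof resembles an idea of Guelman and Liousse (\cite{GL}, Section 3), who build on Novak \cite{Nov} and Minakawa \cite{Min}. They measure the growth rate $\mathcal N_x(f)$ of the number of break points of an interval exchange $f$ along the orbit of $x$. A map commuting with $f$ carries this rate unchanged to other orbits, and a pigeonhole argument then removes the breaks.

We consider a similar rate for a singular diagonal element $s\in G_1$ acting on the suspension. Pieces now multiply exponentially, so the rate is an entropy. The commuting map is a unipotent flow, and we show that a whole segment of fibres along this flow has the same rate as one fibre. By pigeonhole, many of these fibres contain points that no break separates for a long time. We then shear this family of points by a second unipotent element, in the manner of the high entropy method of Einsiedler and Katok \cite{EK}. The nilpotent linear parts cannot follow this shear, which rules out the projective factors given by the theorem of Nevo and Zimmer \cite{NZ}. The plan of producing invariant measures on the suspension is that of \cite{BRW}.

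\begin{rema}
Theorem \ref{theo1} fails in rank one, since surface groups embed in some $dV$ by \cite{BBM}. Examples (1) and (2) show that Theorem \ref{theo2} needs a hypothesis on $L(\rho)$. Our proof does not cover solvable $L(\rho)$, nor irreducible lattices in products of rank one groups.
\end{rema}

\section{Preliminaries.}

The group $\Gamma$ is finitely generated. We fix a finite symmetric generating set, with word length $|\gamma|$. The linear part of an affine map $h$ is written $\vec h$. The letter $C$ stands for constants that may change from line to line.

\subsection{Nilpotent linear parts.}

\begin{lemm}\label{red}
It suffices to prove Theorem \ref{theo2} when $\rho$ is of nilpotent type.
\end{lemm}

\begin{proof}
The group $L=L(\rho)$ is finitely generated, and the identity component of its Zariski closure is nilpotent. By Selberg's Lemma, $L$ has a torsion free finite index subgroup $L_0$ inside this component. Let $\Gamma$ act on $X\times L/L_0$ by $\gamma(x,lL_0)=(h(x),\vec h\,lL_0)$, where $h$ is the affine map of $\rho(\gamma)$ at $x$.

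Choose coset representatives $l_i$ and identify $X\times\{l_iL_0\}$ with a translate of $l_i^{-1}(X)$, these translates being disjoint. The new action is piecewise affine, with linear parts $l_j^{-1}\vec h\,l_i\in L_0$. If its image is finite, so is that of $\rho$.
\end{proof}

From now on, $\rho$ is of nilpotent type and $L=L(\rho)$.

\begin{lemm}\label{blocks}
After a linear change of coordinates, there are an orthogonal $L$-invariant decomposition $\R^d=\bigoplus H_i$ and homomorphisms $\omega_i:L\to\R_{>0}$ with the following property. If $l$ is a linear part of $\rho(\gamma)$ and $w\in H_i$, then
$$C^{-1}(1+|\gamma|)^{-d}\,\omega_i(l)\,|w|\ \leq\ |lw|\ \leq\ C(1+|\gamma|)^{d}\,\omega_i(l)\,|w|.$$
\end{lemm}

\begin{proof}
A connected nilpotent algebraic group is the direct product of a torus and a unipotent group. Let the $H_i$ be the isotypic components of $\R^d$ under the torus. The torus acts on each of them by real or complex scalars, hence by similarities for a suitable inner product. Let $\omega_i$ be the ratio. The unipotent factor preserves the $H_i$ and is triangular in some basis. So a product of $k$ elements taken from a fixed finite subset of it has norm $O(k^d)$, and so has its inverse.
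\end{proof}

\subsection{Blowing up the break sets.}\label{blow} \

\smallskip

Let $\Bbbk\subset\R$ be a countable field over which the pieces and affine maps of the generators are defined. The group $\Lambda=\Bbbk^d\rtimes L$ of affine maps is countable, solvable and torsion free. The next construction is a version of the Denjoy blow-up; compare \cite{Cor} and \cite{CL}.

\begin{defi}
Let $\mathcal A$ be the $\Bbbk$-vector space of affine functions on $\R^d$ with coefficients in $\Bbbk$. The sets $X\cap\{\ell>0\}$, $\ell\in\mathcal A$, taken modulo Lebesgue null sets, generate a countable Boolean algebra. The \textbf{blow-up} $\hX$ is its space of ultrafilters.

For $\gamma\in\Gamma$ and $\xi\in\hX$, let $c(\gamma,\xi)\in\Lambda$ be the affine map of $\rho(\gamma)$ on the piece that belongs to $\xi$.
\end{defi}

The space $\hX$ is compact and metrizable, $\Gamma$ acts on it by homeomorphisms, and $c$ is a locally constant cocycle. A point $\xi$ makes $\mathcal A$ a totally ordered $\Bbbk$-vector space: $\ell$ is positive when $X\cap\{\ell>0\}\in\xi$. This order determines $\xi$. The group $\Lambda$ acts on the orders of $\mathcal A$, and $\gamma\xi=c(\gamma,\xi)\cdot\xi$ as orders.

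\smallskip

We need coordinates on $\hX$. Consider a non zero totally ordered $\Bbbk$-vector space of finite dimension. Its quotient by the largest proper convex subspace is archimedean. So, by H\"older's Theorem, it has a non zero real valued $\Bbbk$-linear form that is non negative on positive elements. This form is unique up to a positive factor, and it determines the sign of every element outside its kernel.

Apply this to $\mathcal A$ with the order $\xi$. As $X$ is bounded, the form is positive on $1$, and after normalization it is the evaluation at a point $x_0\in X$. Let $S$ be the smallest affine subspace defined over $\Bbbk$ that contains $x_0$, and let $F_1$ be its direction. By taking linear parts, the kernel identifies with the space of linear forms over $\Bbbk$ that vanish on $F_1$.

As long as $F_j\neq\R^d$, we repeat the argument on the linear forms over $\Bbbk$ that vanish on $F_j$. It yields a non zero vector $x_j\in F_j^\perp$, defined up to a positive factor. Let $F_{j+1}$ be the smallest subspace defined over $\Bbbk$ that contains $F_j$ and $x_j$. The process ends with $F_{q+1}=\R^d$ for some $0\leq q\leq d$. We put $F_0=0$ and $B_j=F_{j+1}\cap F_j^\perp$, so that $\R^d=B_0\oplus\dots\oplus B_q$.

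\begin{defi}
Let $Y$ be the set of all $y=(\xi,x_1,\dots,x_q)$ as above with $1\leq|x_j|<2$ for $j\geq1$. The \textbf{label} of $y$ is $(S,F_1,\dots,F_{q+1})$ and its \textbf{position} is
$$p(y)=x_0+x_1+\dots+x_q\in\R^d.$$
\end{defi}

There are countably many labels, $p$ is bounded, and $y$ is determined by its label and its position. All these constructions are Borel. Thus $Y$ is a Borel subset of a countable disjoint union of copies of $\R^d$, and we give it the induced topology.

Let $h=c(\gamma,\xi)$. The point $x_0$ and the label attached to $\gamma\xi$ are the images under $h$ of those of $\xi$. Let $\mathrm{pr}_j$ be the orthogonal projection onto $(\vec hF_j)^\perp$. We let $\Gamma$ act on $Y$ by
$$\gamma y=\bigl(\gamma\xi,\ 2^{k_1}\mathrm{pr}_1\vec h\,x_1,\ \dots,\ 2^{k_q}\mathrm{pr}_q\vec h\,x_q\bigr),$$
where the integers $k_j$ bring the norms back into $[1,2)$. We also set $k_0=0$.

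\begin{defi}
The \textbf{symbol} of $\gamma$ at $y$ is $\sigma(\gamma,y)=(\gamma,h,k_1,\dots,k_q)$, and the \textbf{weight} of this symbol is $1+|\gamma|$. The \textbf{derivative} $D(\gamma,y)\in\GL_d(\R)$ is the map equal to $2^{k_j}\mathrm{pr}_j\circ\vec h$ on $B_j$, for $0\leq j\leq q$.
\end{defi}

Since $\mathrm{pr}_j\circ\vec h$ is the map induced by $\vec h$ on $F_{j+1}/F_j$, the definitions give

\begin{propri}\label{basic} \
\begin{enumerate}[(a)]
\item $D$ is a cocycle and $\|D(\gamma,y)^{\pm1}\|\leq C^{|\gamma|}$. Moreover $|k_j|\leq C|\gamma|$, and there are at most $C^j$ symbols of weight $j$.
\item The symbol $\sigma(\gamma,y)$ determines $\sigma(\gamma^{-1},\gamma y)$.
\item Suppose that $y,y'$ have the same label and $\sigma(\gamma,y)=\sigma(\gamma,y')$. Then $\gamma y,\gamma y'$ have the same label, $D(\gamma,y)=D(\gamma,y')$ and
$$p(\gamma y')-p(\gamma y)=D(\gamma,y)\bigl(p(y')-p(y)\bigr).$$
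\item The fibres of $Y\to\hX$ are tori $(\R_{>0}/2^\Z)^q$, and $\Gamma$ permutes their Haar probability measures.
\end{enumerate}
\end{propri}

\subsection{Suspensions.} \

\smallskip

The group $G$ acts on the right on $M=\Gamma\backslash(G\times Y)$ and on $\widehat M=\Gamma\backslash(G\times\hX)$, by $(g,y)t=(gt,y)$. A probability measure $\mu$ on one of these spaces \textbf{lies over Haar} if it projects to the Haar probability measure of $\Gamma\backslash G$. We then fix a Borel disintegration and write $\mu_g$ for the probability measure on the fibre over $\Gamma g$. By Properties \ref{basic} (d), a measure on $\widehat M$ lifts to a measure on $M$ that is invariant under the same elements of $G$.

Let $\cF\subset G$ be a Borel fundamental domain for $\Gamma$. We identify $M$ with $\cF\times Y$, and $\widehat M$ with $\cF\times\hX$. For $m=(g,y)$ and $t\in G$, let $\gamma=\gamma(t,m)$ be the element of $\Gamma$ with $\gamma gt\in\cF$, so that $mt=(\gamma gt,\gamma y)$. We write $\sigma(t,m)$, $D(t,m)$, $c(t,m)$ for the symbol, the derivative and the affine map of this $\gamma$ at $y$. The label and position of $m$ are those of $y$.

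\subsection{Results that will be used.}\label{facts}

\begin{enumerate}[(F1)]
\item \textbf{Integrability} (\cite{Sha}, Section 2, based on \cite{LMR}). The domain $\cF$ can be chosen so that, for each $t\in G$, the function $|\gamma(t,\cdot)|$, which depends only on $g\in\cF$, is integrable. We make this choice.

\smallskip

\item \textbf{Moore's Theorem} (\cite{Zim}, Theorem 2.2.6). Every closed non compact subgroup of $G$ is ergodic on $\Gamma\backslash G$. Hence, if a measure invariant under such a subgroup lies over Haar, so do almost all its ergodic components.

\smallskip

\item \textbf{The Nevo--Zimmer Theorem} (\cite{NZ}, Theorem 1). Let $\nu$ be an ergodic probability measure on a $G_1$-space, stationary for an admissible measure on $G_1$. Either $\nu$ is $G_1$-invariant, or there is a measurable $G_1$-equivariant map, defined $\nu$-almost everywhere, to $G_1/Q$ for some proper parabolic subgroup $Q$.

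\smallskip

\item \textbf{Property (T)} (\cite{Zim}, Theorems 7.1.4 and 9.1.1). Over an ergodic probability preserving action of $G_1$, every measurable cocycle with values in a countable amenable group is cohomologous to one with values in a finite subgroup.

\smallskip

\item \textbf{Oseledets' Theorem} (\cite{Arn}, Chapters 3 and 4). Let $D_k(m)\in\GL_d(\R)$, $k\in\Z$, be a cocycle over an invertible ergodic probability preserving map, with $\log^+\|D_1^{\pm1}\|$ integrable. There is an invariant measurable splitting $\R^d=\bigoplus_\lambda E_\lambda(m)$, indexed by finitely many real numbers, with the following property. For every $\eta>0$ there is a measurable, almost everywhere finite function $C_\eta$ such that, for all $k\in\Z$ and all $w=\sum w_\lambda$,
\begin{equation}\label{osel}
\frac{\max_\lambda e^{k\lambda-\eta|k|}|w_\lambda|}{C_\eta(m)}\ \leq\ |D_k(m)w|\ \leq\ C_\eta(m)\max_\lambda e^{k\lambda+\eta|k|}|w_\lambda|.
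\end{equation}
\end{enumerate}

\section{Growth rate of the pieces and commuting flows.}

In this section, $s\in G$, $\mu$ is an $s$-invariant probability measure on $M$ lying over Haar, and $(u(r))_{r\in\R}$ is a one-parameter subgroup of $G$ that commutes with $s$.

Let $T(m)=ms$ and let $\cP$ be the countable partition of $M$ according to the symbol $\sigma(s,m)$. Its entropy is finite, because the weight is integrable and there are at most $C^j$ symbols of weight $j$. We put
$$\cP_i^j=\bigvee_{k=i}^{j}T^{-k}\cP\qquad\text{and}\qquad\cP_{[J]}=\cP_{-J}^{J-1}.$$
By Properties \ref{basic} (b) and (c), if $m,m'$ have the same label and lie in the same cell of $\cP_{[J]}$, then
\begin{equation}\label{nobreak}
p(m's^k)-p(ms^k)=D(s^k,m)\bigl(p(m')-p(m)\bigr)\qquad\text{for }|k|\leq J.
\end{equation}

\begin{defi}
The \textbf{growth rate of the pieces} of $s$ along the orbit of $m=(g,y)$ is
$$\mathcal N_m(s)=\lim_{J\to\infty}-\frac1{2J}\log\mu_g\bigl(\cP_{[J]}(m)\bigr).$$
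\end{defi}

This rate does not change when the fibre is spread along the commuting flow.

\begin{prop}\label{rate}
For $\mu$-almost every $m=(g,y)$, the rate $\mathcal N_m(s)$ exists and is finite, and for almost every $r\in[0,1]$,
$$\lim_{J\to\infty}-\frac1{2J}\log\int_{-r}^{1-r}\mu_{gu(\tau)}\bigl(\cP_{[J]}(m)\bigr)\,d\tau=\mathcal N_m(s).$$
\end{prop}

\begin{proof}
We work on $M\times[0,1]$ with the measure $\mu\otimes\Leb$, and let $T$ act trivially on the second coordinate $r$. Let $\cB$ be the $\sigma$-algebra generated by the map $((g,y),r)\mapsto\Gamma gu(-r)$, and let $\cB'$ be generated by $\cB$ and $r$. Both are $T$-invariant, as $s$ commutes with $u$.

The variable $\Gamma gu(-r)$ is Haar distributed and independent of $r$. So the conditional information functions are
\begin{align*}
I(\cP_{[J]}\mid\cB')(m,r)&=-\log\mu_g\bigl(\cP_{[J]}(m)\bigr),\\
I(\cP_{[J]}\mid\cB)(m,r)&=-\log\int_{-r}^{1-r}\mu_{gu(\tau)}\bigl(\cP_{[J]}(m)\bigr)\,d\tau.
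\end{align*}

We now follow the usual proof of the Shannon--McMillan--Breiman Theorem. Let $f_j=I(\cP\mid\cP_1^j\vee\cB)$ for $0\leq j\leq\infty$. By the martingale theorem and Chung's Lemma (\cite{Par}, Chapter 2), $f_j\to f_\infty$ almost everywhere and $\sup_jf_j$ is integrable. Hence the functions $e_i=\sup_{j\geq i}|f_j-f_\infty|$ are integrable and decrease to $0$. The chain rule gives
$$I(\cP_{[J]}\mid\cB)=\sum_{k=-J}^{J-1}f_{J-1-k}\circ T^k.$$
For fixed $i$, this differs from $\sum_{k=-J}^{J-1}f_\infty\circ T^k$ by at most
$$\sum_{k=-J}^{J-1}e_i\circ T^k+\sum_{k=J-i}^{J-1}e_0\circ T^k.$$
We apply Birkhoff's Theorem and then let $i\to\infty$. It follows that $\frac1{2J}I(\cP_{[J]}\mid\cB)$ converges almost everywhere to $\mathbb E(f_\infty\mid\mathcal I)$, where $\mathcal I$ is the $\sigma$-algebra of $T$-invariant sets. The same holds for $\cB'$, with $f'_\infty=I(\cP\mid\cP_1^\infty\vee\cB')$. It remains to see that $f_\infty=f'_\infty$.

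\begin{quote}
Let $\varphi$ be a bounded function of $r$ and $\psi=\mathbb E(\varphi\mid\cP_0^\infty\vee\cB)$. As $\varphi$ is $T$-invariant, $\psi\circ T=\mathbb E(\varphi\mid\cP_1^\infty\vee\cB)$. So $\psi\circ T$ is an orthogonal projection of $\psi$ with the same $L^2$-norm, and $\psi\circ T=\psi$. This says that $r$ and $\cP$ are conditionally independent given $\cP_1^\infty\vee\cB$, which gives $f_\infty=f'_\infty$.
\end{quote}
The two limits therefore agree.
\end{proof}

Consequently, a single cell must meet many fibres.

\begin{lemm}\label{pigeon}
Let $Z\subset M$ be a Borel set with $\mu(Z)>0$, and let $\varepsilon>0$. There is $g_0\in G$ with the following property. For every large $J$, there are a cell $\Omega$ of $\cP_{[J]}$ and a set $R\subset[0,1]$ with $\Leb(R)\geq e^{-\varepsilon J}$ such that $Z\cap\Omega$ meets the fibre over $\Gamma g_0u(r)$ for all $r\in R$.
\end{lemm}

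\begin{proof}
By Proposition \ref{rate}, after replacing $Z$ by a subset of positive measure, there is $J_0$ such that
$$\mu_g\bigl(\cP_{[J]}(m)\bigr)\leq e^{\varepsilon J/2}\int_{-1}^1\mu_{gu(\tau)}\bigl(\cP_{[J]}(m)\bigr)\,d\tau$$
for all $m=(g,y)\in Z$ and $J\geq J_0$. As Haar measure is $u$-invariant, some $g_0$ satisfies $\int_0^1\mu_{g_0u(r)}(Z)\,dr\geq\mu(Z)$.

For a cell $\Omega$, let $R_\Omega=\{r\in[0,1]:\mu_{g_0u(r)}(Z\cap\Omega)>0\}$. Then
\begin{align*}
\mu(Z)&\leq\sum_\Omega\int_{R_\Omega}\mu_{g_0u(r)}(\Omega)\,dr\\
&\leq e^{\varepsilon J/2}\sum_\Omega\Leb(R_\Omega)\int_{-1}^2\mu_{g_0u(\tau)}(\Omega)\,d\tau\ \leq\ 3e^{\varepsilon J/2}\sup_\Omega\Leb(R_\Omega).
\end{align*}
For large $J$, some $R_\Omega$ has the required measure.
\end{proof}

\section{Proof of Proposition \ref{inv}.}

\subsection{A measure and three elements of $G_1$.} \

\smallskip

Let $P$ be a minimal parabolic subgroup of $G_1$ and $K$ be a maximal compact subgroup. The probability measures on $\Gamma\backslash(G\times\Sigma)$ that lie over Haar form a non empty compact convex set. As $P$ is amenable, one of them, $\widehat\mu$, is $P$-invariant. By (F2) we may take it $P$-ergodic.

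The measure $\nu=\int_K\widehat\mu k\,dk$ lies over Haar and is $G_1$-ergodic. It is stationary for every bi-$K$-invariant admissible measure on $G_1$, because the $K$-invariant probability measure on $G_1/P$ is. We will show that $\nu$ is $G_1$-invariant. \textbf{In the rest of this section, we suppose that it is not.}

\smallskip

By (F3), there are a proper parabolic subgroup $Q\supset P$ and a measurable map $\Pi$ to $G_1/Q$ with $\Pi(mt)=t^{-1}\Pi(m)$. We may assume that this holds for all $t\in G_1$ and all $m$ in a $G_1$-invariant Borel set of full $\nu$-measure (\cite{Zim}, Proposition B.5). That set also has full $\widehat\mu$-measure. The only $P$-invariant probability measure on $G_1/Q$ is the Dirac mass at $Q$, so $\Pi=Q$ holds $\widehat\mu$-almost everywhere.

Let $M_0\subset M$ be the preimage of $\Pi^{-1}(Q)$. Let $U$ be the unipotent radical of the parabolic subgroup opposite to $Q$, with Lie algebra $\mathfrak u$. Since $U\cap Q=\{1\}$,
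\begin{equation}\label{transv}
m\in M_0,\quad v\in U,\quad mv\in M_0\qquad\Longrightarrow\qquad v=1.
\end{equation}

We now use the rank of $G_1$. Consider the restricted roots of $G_1$, ordered by $P$, with root spaces $\mathfrak g_\chi$. Choose a simple root $\alpha$ with $\mathfrak g_{-\alpha}\subset\mathfrak u$, and a simple root $\beta$ adjacent to $\alpha$ in the Dynkin diagram. Then $-\alpha-\beta$ is a root, its root space lies in $\mathfrak u$, and $-\alpha+\beta$ is not a root.

Let $W_\beta\in\mathfrak g_\beta\setminus\{0\}$. As $\langle-\alpha,\beta\rangle>0$, the representation theory of $\mathfrak{sl}_2$ gives $[W_\beta,\mathfrak g_{-\alpha-\beta}]=\mathfrak g_{-\alpha}$. So we can choose $W_0\in\mathfrak g_{-\alpha-\beta}$ such that $W_1=-[W_\beta,W_0]\neq0$. Finally, choose $A$ in the split Cartan subspace with $\alpha(A)=1$ and $\beta(A)=-1$. We set
$$s=\exp A,\qquad u(r)=\exp(rW_0),\qquad n=\exp W_\beta.$$
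Then $s$ commutes with $u$, whereas the sheared flow $v(r)=n^{-1}u(r)n$ satisfies
\begin{equation}\label{shear}
s^{-k}\,v(r)\,s^k=\exp\bigl(r(W_0+e^kW_1)\bigr)\in U.
\end{equation}

Lift $\widehat\mu$ to $M$, and let $\mu$ be a typical ergodic component of this lift for the closed subgroup $s^\Z\ltimes\exp(\R W_\beta)$ of $P$. Conjugation by $s$ contracts $\exp(\R W_\beta)$. So, by Mautner's Lemma, $s$-invariant functions in $L^2(\mu)$ are invariant under the whole subgroup. Together with (F2), this shows:
\begin{quote}
\emph{$\mu$ lies over Haar, is invariant under $s$ and $n$, is $s$-ergodic, and $\mu(M_0)=1$.}
\end{quote}

\subsection{The neutral direction.} \

\smallskip

By (F1) and Properties \ref{basic} (a), Oseledets' Theorem applies to the cocycle $D(s^k,m)$. Let $E_\lambda(m)$ be its Oseledets spaces, with $E_0=0$ if $0$ is not an exponent. The next lemma is the only place in this section where the hypothesis on $L$ is used.

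\begin{lemm}\label{neutral}
For $\mu$-almost every $m$, we have $D(n,m)E_0(m)=E_0(mn)$.
\end{lemm}

\begin{proof}
We first consider the cocycle $l_k(m)$ of linear parts of $c(s^k,m)$. By Birkhoff's Theorem, almost everywhere $|\gamma(s^k,m)|=O(|k|)$, and $\frac1k\log\omega_i(l_k(m))$ tends to a constant $\kappa_i$ as $k\to\pm\infty$. Let $H^\kappa$ be the sum of the $H_i$ with $\kappa_i=\kappa$. By Lemma \ref{blocks}, all singular values of $l_k(m)$ on $H^\kappa$ are $e^{k\kappa+o(|k|)}$. So the Oseledets spaces of $l_k$ are the $H^\kappa$. They are constant, mutually orthogonal and $L$-invariant.

By ergodicity, the integer $q$ is almost everywhere constant. Each $F_j$ is an invariant subbundle for $l_k$. Applying Oseledets' Theorem to it, we get for almost every $m=(g,y)$
$$F_j(y)=\bigoplus_\kappa F_j(y)\cap H^\kappa\qquad\text{for all }j.$$
The set $Y_0$ of points $y$ that have this property and this value of $q$ is $\Gamma$-invariant. For $y\in Y_0$, the space $\R^d$ is the orthogonal sum of the spaces $B_{j,\kappa}(y)=B_j(y)\cap H^\kappa$, and the projections $\mathrm{pr}_j$ preserve each $H^\kappa$. Therefore
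\begin{equation}\label{equiv}
D(\gamma,y)B_{j,\kappa}(y)=B_{j,\kappa}(\gamma y)\qquad\text{for all }\gamma\in\Gamma,\ y\in Y_0.
\end{equation}

The space $B_{j,\kappa}$ is isometric to the subquotient $(F_{j+1}\cap H^\kappa)/(F_j\cap H^\kappa)$ of $H^\kappa$. Hence all its non zero vectors have exponent $\kappa+\log2\int k_j\,d\mu$ under $D(s^k,m)$, where $k_j$ is the entry of $\sigma(s,\cdot)$. So $E_0(g,y)$ is the sum of the $B_{j,\kappa}(y)$ over a fixed set of pairs $(j,\kappa)$. As $n$ preserves $\mu$, this description holds at both $m$ and $mn$ for almost every $m$. We conclude by \eqref{equiv} with $\gamma=\gamma(n,m)$.
\end{proof}

\subsection{Separation along the sheared flow.}

\begin{defi}
A \textbf{$v$-family} is a family of points $(g_1v(r),y_r)\in\cF\times Y$, $r\in R$, all with the same label, where $g_1\in G$ and $R\subset[0,1]$. Its \textbf{width} is the outer Lebesgue measure of $R$.
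\end{defi}

\begin{lemm}\label{separ}
There are $\varepsilon_0>0$ and a Borel set $Z_1\subset M$ with $\mu(Z_1)>\frac9{10}$ such that, for all large $N$, the following holds. Every $v$-family in $Z_1$ of width at least $e^{-N/5}$ contains points $m,m'$ with
$$\max_{0\leq k\leq N}\bigl|D(s^k,m)\bigl(p(m')-p(m)\bigr)\bigr|\geq\varepsilon_0.$$
\end{lemm}

\begin{proof}
Let $0<\theta<\frac14$. A \emph{record} is a subset $I$ of $\{0,\dots,N-1\}$ together with a symbol attached to each element of $I$, the total weight being at most $\theta N$. In particular $\#I\leq\theta N$. By Properties \ref{basic} (a), there are at most $(2C)^j$ finite sequences of symbols of total weight $j$. So we can fix $\theta$ small enough that, for large $N$, there are at most $e^{N/4}$ records.

Let $\mathsf w(m)$ be the weight of $\sigma(s,m)$; it is integrable. By Lusin's Theorem there is a set $\cK\subset M_0\subset\cF\times Y$, compact in $G\times Y$, such that the restriction of $\sigma(s,\cdot)$ to $\cK$ is locally constant and $\int_{M\setminus\cK}\mathsf w\,d\mu<\frac\theta{10}$. By the maximal ergodic inequality, the set
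$$Z_1=\Bigl\{m\ :\ \sum_{k=0}^{N-1}(\mathsf w\,\mathbf 1_{M\setminus\cK})(ms^k)\leq\theta N\ \text{ for all }N\geq1\Bigr\}$$
has measure greater than $\frac9{10}$. Each $m\in Z_1$ has a record, made of the times $k<N$ with $ms^k\notin\cK$ and of the symbols $\sigma(s,ms^k)$ at these times.

\begin{claim}\label{close}
There is $\varepsilon_0>0$ with the following property. If $(g,y)$ and $(g',y')$ are points of $\cK$ with the same label, $g^{-1}g'\in U$ and $|p(y')-p(y)|<\varepsilon_0$, then $\sigma(s,\cdot)$ takes the same value at both.
\end{claim}

\begin{quote}
Otherwise, there is a sequence of such pairs with different symbols and $|p(y')-p(y)|\to0$. Since $U$ is closed, a subsequence converges to a pair $(g,y)$, $(gv,y)$ of points of $\cK$ with $v\in U$. By \eqref{transv}, $v=1$. This contradicts the local constancy of the symbol on $\cK$.
\end{quote}

Consider a $v$-family in $Z_1$ for which the conclusion of the lemma fails. Let $m,m'$ be two of its points, with parameters $r,r'$, that have the same record. We show by induction that $\sigma(s,ms^k)=\sigma(s,m's^k)$ for $0\leq k<N$.

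Suppose that the symbols agree at all times before $k$. Then $\gamma(s^k,m)=\gamma(s^k,m')$. So, writing $ms^k=(g,y)$ and $m's^k=(g',y')$ in $\cF\times Y$, formula \eqref{shear} gives
\begin{equation}\label{displ}
g^{-1}g'=\exp\bigl((r'-r)(W_0+e^kW_1)\bigr)\in U.
\end{equation}
By Properties \ref{basic} (c), $y$ and $y'$ have the same label and
$$|p(y')-p(y)|=\bigl|D(s^k,m)\bigl(p(m')-p(m)\bigr)\bigr|<\varepsilon_0.$$
If $k$ is a time of the common record, the symbols at time $k$ agree by definition. If it is not, both points lie in $\cK$ and the symbols agree by Claim \ref{close}. This completes the induction.

As $\theta<\frac14$, some $k\in[\frac N2,N)$ is not a time of the record. For this $k$, the element \eqref{displ} lies in a compact subset of $U$ that depends only on $\cK$. Since $\exp:\mathfrak u\to U$ is a homeomorphism, $|r'-r|\leq Ce^{-N/2}$.

Summing over the records, the width of the family is at most $Ce^{N/4}e^{-N/2}$. For large $N$ this is less than $e^{-N/5}$.
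\end{proof}

\subsection{End of the proof.} \

\smallskip

We construct $v$-families that contradict Lemma \ref{separ}. Let $\lambda^*$ be the largest absolute value of an exponent of $D(s^k,m)$. We fix
\begin{itemize}
\item $\delta=\frac1{5(d+2)}$ and $b=\lambda^*+1$,
\item $\eta\in(0,\frac\delta2]$ such that $\eta\leq\frac{|\lambda|}2$ for every non zero exponent $\lambda$,
\item an integer $a\geq1$ such that $a\frac{|\lambda|}2\geq b$ for every non zero exponent $\lambda$.
\end{itemize}

Let $Z_2$ be a Borel set of measure greater than $\frac9{10}$ on which the function $C_\eta$ of \eqref{osel} is bounded and the conclusion of Lemma \ref{neutral} holds. The element $n$ preserves $\mu$, and there are countably many labels and symbols. So there is a Borel set $Z\subset Z_2$ of positive measure such that
\begin{itemize}
\item $Zn\subset Z_1\cap Z_2$,
\item the label and the symbol $\sigma(n,\cdot)$ are constant on $Z$, and hence so is $D(n,\cdot)$,
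\item the projection of $Z$ to $\cF$ is relatively compact in $G$.
\end{itemize}
In what follows, constants do not depend on $N$.

\smallskip

Apply Lemma \ref{pigeon} to $Z$, with $\varepsilon=\delta/a$ and $J=aN$. For large $N$, we get a set $R$ with $\Leb(R)\geq e^{-\delta N}$ and points
$$m_r=(\gamma_rg_0u(r),y_r)\in Z,\qquad r\in R,\quad\gamma_r\in\Gamma,$$
all in one cell of $\cP_{[aN]}$. By relative compactness, the $\gamma_r$ belong to a finite set that does not depend on $N$.

Cover the bounded set $p(Y)$ by at most $Ce^{d\delta N}$ sets of diameter $e^{-\delta N}$. Passing to a subset of $R$, we may assume that $\gamma_r$ is a constant $\gamma$ and that all $p(m_r)$ lie in one of these sets. The outer measure of $R$ is then at least $C^{-1}e^{-(d+1)\delta N}$, which exceeds $e^{-N/5}$ for large $N$.

Let $\gamma'$ be the value of $\gamma(n,\cdot)$ on $Z$. The points
$$m_rn=\bigl(\gamma'\gamma g_0n\,v(r),\ \gamma'y_r\bigr),\qquad r\in R,$$
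form a $v$-family in $Z_1$ of width at least $e^{-N/5}$.

\smallskip

Take $m=m_r$ and $m'=m_{r'}$ with $r,r'\in R$, and decompose $w=p(m')-p(m)$ along the $E_\lambda(m)$. As $|w|\leq e^{-\delta N}$, inequality \eqref{osel} with $k=0$ gives
$$|w_0|\leq Ce^{-\delta N}.$$
By \eqref{nobreak} and the boundedness of $p$, we have $|D(s^{\pm aN},m)w|\leq C$. So \eqref{osel} with $k=\pm aN$ gives
$$|w_\lambda|\leq Ce^{-aN(|\lambda|-\eta)}\leq Ce^{-bN}\qquad\text{for }\lambda\neq0.$$

By Properties \ref{basic} (c), $p(m'n)-p(mn)=D(n,m)w$. By Lemma \ref{neutral}, this is the sum of a vector of $E_0(mn)$ of norm at most $Ce^{-\delta N}$ and of a vector of norm at most $Ce^{-bN}$. Since $mn\in Z_2$, we get for $0\leq k\leq N$
$$\bigl|D(s^k,mn)\bigl(p(m'n)-p(mn)\bigr)\bigr|\leq Ce^{(\eta-\delta)N}+Ce^{(\lambda^*+\eta-b)N}.$$
The right hand side does not depend on $r,r'$ and tends to $0$. For large $N$ this contradicts Lemma \ref{separ}.

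Hence $\nu$ is $G_1$-invariant, and Proposition \ref{inv} is proved. \qed

\section{Proofs of Theorems \ref{theo1} and \ref{theo2} and of the corollaries.}

\begin{lemm}\label{finorb}
Let $\rho$ be of nilpotent type and $\Sigma\subset\hX$ be non empty, closed and $\Gamma$-invariant. There are $\xi\in\Sigma$ and a finite index subgroup $\Gamma'<\Gamma$ such that $c(\gamma,\xi)=\id$ for all $\gamma\in\Gamma'$.
\end{lemm}

\begin{proof}
By Proposition \ref{inv} and (F2), the space $\Gamma\backslash(G\times\Sigma)$ has an ergodic $G_1$-invariant probability measure $\nu$ lying over Haar. We view $\nu_g$ as a measure on $\Sigma$, by means of $\xi\mapsto\Gamma(g,\xi)$. Then $\nu_{\gamma g}=\gamma\nu_g$ for $\gamma\in\Gamma$, and $\nu_{gt}=\nu_g$ for $t\in G_1$ and almost every $g$.

The group $\Lambda$ is amenable and torsion free. So (F4) gives a measurable map $f:\cF\times\Sigma\to\Lambda$ with $c(t,m)=f(mt)f(m)^{-1}$ almost everywhere, for each $t\in G_1$. We extend $f$ to $G\times\Sigma$ by
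$$f(\gamma g,\gamma\xi)=c(\gamma,\xi)f(g,\xi).$$
The previous identity becomes $f(gt,\xi)=f(g,\xi)$.

The order $f(g,\xi)^{-1}\cdot\xi$ on $\mathcal A$ is then invariant under both $\Gamma$ and $G_1$. By ergodicity it is almost everywhere equal to a fixed order $\xi_0$. Hence $(\xi,f(g,\xi))$ almost surely belongs to the countable set
$$\mathcal S=\{(\xi,h)\in\Sigma\times\Lambda\ :\ \xi=h\cdot\xi_0\},$$
on which $\Gamma$ acts by $\gamma(\xi,h)=(\gamma\xi,c(\gamma,\xi)h)$.

Push $\nu_g$ to $\mathcal S$ by $\xi\mapsto(\xi,f(g,\xi))$, and let $\Theta(g)$ be the finite non empty set of points of maximal mass. Almost everywhere, $\Theta(\gamma g)=\gamma\Theta(g)$ for $\gamma\in\Gamma$ and $\Theta(gt)=\Theta(g)$ for $t\in G_1$. We claim that $\Theta$ is essentially constant.

\begin{quote}
For $z\in G$, consider the set $\{\Gamma g:\Theta(gz)\neq\Theta(g)\}$. It is essentially $G_1$-invariant because $G_1$ is normal, so its measure is $0$ or $1$ by (F2). As $\Theta$ is measurable with countably many values, this measure tends to $0$ when $z\to1$. Thus the elements $z$ for which it vanishes form an open subgroup of the connected group $G$. This subgroup is $G$, and the claim follows from Fubini's Theorem.
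\end{quote}

The value of $\Theta$ is a finite $\Gamma$-invariant subset of $\mathcal S$. Take a point $(\xi,h)$ in it and let $\Gamma'$ be its stabilizer.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{theo2}.} By Lemma \ref{red}, we may assume that $\rho$ is of nilpotent type. Let $O$ be the set of $\xi\in\hX$ for which there are a neighbourhood of $\xi$ and a finite index subgroup of $\Gamma$ such that $c=\id$ on their product. Note that $c(\gamma,\xi)=\id$ implies $\gamma\xi=\xi$. The set $O$ is open, and it is $\Gamma$-invariant by the cocycle identity.

Suppose that $\Sigma=\hX\setminus O$ is not empty, and let $\xi$ and $\Gamma'$ be given by Lemma \ref{finorb}. The group $\Gamma'$ is finitely generated and $c$ is locally constant. So there is a neighbourhood of $\xi$ on which $c(\gamma,\cdot)=\id$ for each generator $\gamma$ of $\Gamma'$. These generators fix the neighbourhood pointwise, so $c(\gamma,\cdot)=\id$ on it for all $\gamma\in\Gamma'$. Thus $\xi\in O$, a contradiction.

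Hence $O=\hX$. By compactness, finitely many of the neighbourhoods cover $\hX$. The intersection of the corresponding subgroups has finite index in $\Gamma$ and lies in the kernel of $\rho$. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{theo1}.} The group $dV$ is a subgroup of $\PA([0,1]^d)$ with diagonal linear parts. So $L(\rho)$ is abelian and Theorem \ref{theo2} applies. \qed

\medskip

\noindent\textbf{Proof of Corollary \ref{coro1}.} The groups in Item (1) are infinite lattices in $\SL_k(\R)$ and $\mathrm{Sp}_{2k}(\R)$, which are simple of real rank at least two. Item (2) follows, since $\GL_3(\Z)$ is a finitely generated group of finite state automorphisms of a rooted tree by \cite{BS}. \qed

\medskip

\noindent\textbf{Proof of Corollary \ref{coro2}.} The group of monomial matrices and the group of linear similarities of the plane are virtually abelian, so Theorem \ref{theo2} applies. \qed

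\begin{thebibliography}{BBMZ23}

\bibitem[Arn98]{Arn}
Ludwig Arnold.
\newblock {\em Random dynamical systems}.
\newblock Springer, Berlin, 1998.

\bibitem[BBM20]{BBM}
James Belk, Collin Bleak, and Francesco Matucci.
\newblock Embedding right-angled Artin groups into Brin--Thompson groups.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 169:225--229, 2020.

\bibitem[BBMZ23]{BBMZ}
James Belk, Collin Bleak, Francesco Matucci, and Matthew C.~B. Zaremsky.
\newblock Progress around the Boone--Higman conjecture.
\newblock {\em arXiv:2306.16356}, 2023.

\bibitem[BFH22]{BFH}
Aaron Brown, David Fisher, and Sebastian Hurtado.
\newblock Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T).
\newblock {\em Ann. of Math. (2)}, 196:891--940, 2022.

\bibitem[Bir20]{Bir}
Jean-Camille Birget.
\newblock The word problem of the Brin--Thompson group is coNP-complete.
\newblock {\em J. Algebra}, 553:268--318, 2020.

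\bibitem[Bri04]{Bri}
Matthew~G. Brin.
\newblock Higher dimensional Thompson groups.
\newblock {\em Geom. Dedicata}, 108:163--192, 2004.

\bibitem[BRW22]{BRW}
Aaron Brown, Federico Rodriguez~Hertz, and Zhiren Wang.
\newblock Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds.
\newblock {\em Ann. of Math. (2)}, 196:941--981, 2022.

\bibitem[BS98]{BS}
Andrew~M. Brunner and Said Sidki.
\newblock The generation of $\GL(n,\Z)$ by finite state automata.
\newblock {\em Internat. J. Algebra Comput.}, 8:127--139, 1998.

\bibitem[CL22]{CL}
Yves Cornulier and Octave Lacourte.
\newblock On groups of rectangle exchange transformations.
\newblock {\em arXiv:2209.02300}, 2022.

\bibitem[Cor21]{Cor}
Yves Cornulier.
\newblock Commensurating actions for groups of piecewise continuous transformations.
\newblock {\em Ann. H. Lebesgue}, 4:1457--1520, 2021.

\bibitem[CS24]{CS}
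Antonin Callard and Ville Salo.
\newblock Distortion element in the automorphism group of a full shift.
\newblock {\em Ergodic Theory Dynam. Systems}, 44, 2024.

\bibitem[DFG13]{DFG}
Fran\c{c}ois Dahmani, Koji Fujiwara, and Vincent Guirardel.
\newblock Free groups of interval exchange transformations are rare.
\newblock {\em Groups Geom. Dyn.}, 7:883--910, 2013.

\bibitem[EK03]{EK}
Manfred Einsiedler and Anatole Katok.
\newblock Invariant measures on $G/\Gamma$ for split simple Lie groups.
\newblock {\em Comm. Pure Appl. Math.}, 56:1184--1221, 2003.

\bibitem[Far03]{Far}
Daniel~S. Farley.
\newblock Proper isometric actions of Thompson's groups on Hilbert space.
\newblock {\em Int. Math. Res. Not.}, (45):2409--2414, 2003.

\bibitem[FSS26]{FSS}
Francesco Fournier-Facio, Roman Sauer, and Eduard Schesler.
\newblock Higher Brin--Thompson groups are Kazhdan.
\newblock {\em arXiv:2610.09524}, 2026.

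\bibitem[GL23]{GL}
Nancy Guelman and Isabelle Liousse.
\newblock Interval exchange transformations groups. Free actions and dynamics of virtually abelian groups.
\newblock {\em arXiv:2305.04642}, 2023.

\bibitem[KS26]{KS}
Sadayoshi Kojima and Xiaobing Sheng.
\newblock On subgroups of Brin--Thompson groups $nV$.
\newblock {\em arXiv:2603.18410}, 2026.

\bibitem[LMR00]{LMR}
Alexander Lubotzky, Shahar Mozes, and M.~S. Raghunathan.
\newblock The word and Riemannian metrics on lattices of semisimple groups.
\newblock {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, (91):5--53, 2000.

\bibitem[Min97]{Min}
Hiroyuki Minakawa.
\newblock Classification of exotic circles of $\mathrm{PL}_+(S^1)$.
\newblock {\em Hokkaido Math. J.}, 26:685--697, 1997.

\bibitem[Nov09]{Nov}
Christopher~F. Novak.
\newblock Discontinuity-growth of interval-exchange maps.
\newblock {\em J. Mod. Dyn.}, 3:379--405, 2009.

\bibitem[NZ02]{NZ}
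Amos Nevo and Robert~J. Zimmer.
\newblock A structure theorem for actions of semisimple Lie groups.
\newblock {\em Ann. of Math. (2)}, 156:565--594, 2002.

\bibitem[Par69]{Par}
William Parry.
\newblock {\em Entropy and generators in ergodic theory}.
\newblock W. A. Benjamin, New York, 1969.

\bibitem[Sha00]{Sha}
Yehuda Shalom.
\newblock Rigidity of commensurators and irreducible lattices.
\newblock {\em Invent. Math.}, 141:1--54, 2000.

\bibitem[Ye13]{Ye}
Shengkui Ye.
\newblock Piecewise linear actions and Zimmer's program.
\newblock {\em arXiv:1301.6366}, 2013.

\bibitem[Zim84]{Zim}
Robert~J. Zimmer.
\newblock {\em Ergodic theory and semisimple groups}.
\newblock Birkh\"auser, Basel, 1984.

\end{thebibliography}
\end{document}
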